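\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\newcommand{\proj}[1]{|#1\rangle\langle #1|}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\vep}{\varepsilon}

\title[Key Distribution without Sifting]{Quantum Key Distribution without Sifting up to the Entanglement-Breaking Limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A prepare-and-measure protocol is a key distribution protocol in which signals are sent and measured one at a time and all further processing is classical. Since 2002, the highest error rates known to be tolerable have been $27.6\%$ for the six-state scheme and $20\%$ for BB84, and these were recently proved optimal for the sifted key. In this work, both are exceeded by never announcing the bases. The six-state scheme is shown to give a key at a positive rate, secure against general attacks, at every error rate below $1/3$. This is the intercept-resend limit. More generally, a qubit channel supports prepare-and-measure key distribution if and only if it is not entanglement breaking. BB84 is shown to tolerate every error rate below $\sqrt3-3/2\approx 23.2\%$.
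\end{abstract}

\maketitle

\section{Introduction}\label{ss:intro}

The amount of noise that a quantum key distribution system can bear depends on the classical codes applied to its data. Shor and Preskill \cite{SP} reduced the security of BB84 \cite{BB84} to the performance of a Calderbank-Shor-Steane code, that is, of a conjugate pair of classical linear codes. Hamada \cite{Hamada} constructed in polynomial time pairs that achieve the rate $1-H(W_1)-H(W_2)$, where $W_1$ and $W_2$ are the distributions of bit and phase errors. For BB84, this rate vanishes at an error rate of $11\%$. Our subject is how far classical coding can go beyond this point.

Gottesman and Lo \cite{GL} placed a two-way stage in front of the code, and reached $18.9\%$ for BB84 and $26.4\%$ for the six-state scheme \cite{Bruss}. Chau \cite{Chau} raised these to $1/5$ and $(5-\sqrt5)/10\approx27.6\%$. Intercept-resend attacks exclude a key at $1/4$ and $1/3$, respectively. The gaps disappear if the eavesdropper must measure each signal at once \cite{AMG}, but against general attacks no protocol has entered them. Bae and Ac\'{\i}n \cite{BA} suggested that some channels that preserve entanglement may be useless for prepare-and-measure schemes. After further negative results \cite{MRDL}, Khatri and L\"utkenhaus \cite{KL} conjectured that Chau's value is optimal. The conjecture concerns the \emph{sifted key}, the bits that remain after the bases have been announced. It was recently confirmed, for both schemes, in \cite{SBE,Resolution,Tight}. It is also shown in \cite{Tight} that every entangled two-qubit state gives a key if both parties can apply two-qubit quantum operations. Whether a prepare-and-measure protocol can reach $1/3$ is stated as an open question in \cite{Pirandola}.

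This work answers that question affirmatively. The signals and measurements are the usual ones, but the bases are kept secret and are treated as part of the data. The resulting error thresholds are as follows.
\begin{center}
\begin{tabular}{lccc}
 & sifted key & this work & upper bound\\ \hline
six-state & $27.6\%$ & $1/3$ & $1/3$\\
BB84 & $20\%$ & at least $23.2\%$ & $1/4$
\end{tabular}
\end{center}
The first line is a case of Theorem~\ref{th:main}. That theorem implies that every entangled two-qubit state, and every one-copy distillable state in any finite dimension, gives a key by single-copy measurements and classical processing. Thus for qubits, entanglement is not only necessary \cite{CLL} but also sufficient for prepare-and-measure key distribution.

The paper is organized as follows. Section~\ref{ss:pre} fixes the model, and Section~\ref{ss:theme} explains the problem and the idea. Section~\ref{ss:filter} reduces security to one inequality for a finite block. The main theorem is proved in Section~\ref{ss:main}. BB84 requires a different construction, which is prepared in Section~\ref{ss:gauss} and applied in Section~\ref{ss:bb84}. Section~\ref{ss:sum} contains a summary and remarks.

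\section{Preliminaries}\label{ss:pre}

We use the entanglement-based description. In each of $N$ rounds, Alice and Bob apply fixed measurements (POVMs) $\sP=(P_x)$ on $\CC^{d_A}$ and $\sP'=(P'_y)$ on $\CC^{d_B}$, with finitely many outcomes. The joint state of the $N$ rounds is arbitrary, and the eavesdropper Eve holds a purification. A \emph{post-processing} acts on the outcomes by classical computation, private randomness and authenticated public discussion. It either aborts or gives each party a key. It is \emph{$\vep$-secure} if, for every input state, its output is within trace distance $\vep$ of the ideal output. In the latter, the keys are replaced, unless the protocol aborts, by one uniform string independent of Eve's system and of the discussion.

We say that $(\sP,\sP')$ \emph{yields a key from} a state $\rho$ if there are $\vep_N$-secure post-processings such that $\vep_N\to0$, the key length is at least a positive constant times $N$ for large $N$, and the probability of aborting on $\rho^{\otimes N}$ tends to zero. No measurements yield a key from a separable state \cite{CLL}.

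Let $\Phi$ denote the standard maximally entangled state, and let $\rho=(\mathrm{id}\otimes\mathcal N)(\Phi)$ be the Choi state of a channel $\mathcal N$. Then Alice's measurement amounts to sending the state $P_x^{\rm T}/\Tr P_x$ with probability $\Tr P_x/d_A$. Hence a key from $\rho$ means a prepare-and-measure protocol for $\mathcal N$.

The \emph{six-state measurement} consists of the six eigenprojections of the Pauli matrices $X,Y,Z$, each multiplied by $1/3$. The \emph{BB84 measurement} consists of the four eigenprojections of $X,Z$, each multiplied by $1/2$. An outcome thus records both a basis and a bit. The error rate $Q\in[0,1/2]$ is represented by the state
\[
\rho_Q=(1-2Q)\Phi+\tfrac Q2 I .
\]
There is no loss in this choice. A public random symmetry of the signal states, which only relabels outcomes, turns the statistics of any qubit channel with average error rate $Q$ into those of $\rho_Q$. A measurement is \emph{informationally complete} if its elements span the Hermitian matrices. The six-state measurement has this property and the BB84 measurement does not.

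For positive trace-class operators, not necessarily normalized, the fidelity is $F(\sigma,\sigma')=\|\sqrt\sigma\sqrt{\sigma'}\|_1$. It is multiplicative under tensor products, continuous in the trace norm, and nondecreasing under partial trace. It satisfies
\begin{equation}\label{eq:uhlmann}
F(VV^\dagger,WW^\dagger)=\|V^\dagger W\|_1 .
\end{equation}
Two equiprobable states of fidelity $F$ cannot be distinguished with error probability below $F^2/4$. For these facts and for smooth entropies, see \cite{Tomamichel}. Entropies are in bits, and $h$ is the binary entropy function.

\section{Theme}\label{ss:theme}

The question is this: \emph{from which entangled states do single-copy measurements yield a key?}

Any decision that Alice bases on a block of outcomes is described by an operator $\sum_x f(x)P_{x_1}\otimes\cdots\otimes P_{x_k}$ with $f\ge0$. Once her bases are public, these operators are diagonal in a known product basis. With secret bases and an informationally complete measurement, they fill a cone that has the identity in its interior.

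A party with a quantum computer could project $k$ qubits onto $\ket{0\cdots0}\pm t\ket{1\cdots1}$. This combines the parity check of a repetition code with a measurement in the conjugate basis, as in \cite{BBPSSW,Tight}. These projections are entangled, so they lie outside the cone. For small $t$, however, they are close to $\proj{0\cdots0}$, and adding a small multiple $\vep I$ brings them inside. The added noise is much larger than the useful correlation, which has order $t^2$. The point is that the noise is the same for both signs, so that its cost is only of order $\vep t^2$.

\section{Filters and a Criterion for Security}\label{ss:filter}

A \emph{filter} of length $n$ consists of four operators
\[
A_s=\sum_{x}f_s(x)\,P_{x_1}\otimes\cdots\otimes P_{x_n},\qquad
B_s=\sum_{y}f'_s(y)\,P'_{y_1}\otimes\cdots\otimes P'_{y_n},\qquad s=\pm,
\]
with $f_s,f'_s\ge0$. To apply it, scale the coefficients by a common constant so that $f_++f_-\le1$ and $f'_++f'_-\le1$. On seeing $x$, Alice accepts and sets $S=s$ with probability $f_s(x)$, and otherwise rejects. Bob obtains $S'$ likewise. They announce only whether they accept.

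Suppose each round has the state $\tau$. Up to an isometry and a transposition, which affect neither entropies nor fidelities, Eve's unnormalized state for $S=s$, $S'=s'$ is
\[
\sigma_{ss'}=\sqrt{\tau^{\otimes n}}\,(A_s\otimes B_{s'})\sqrt{\tau^{\otimes n}} .
\]
Put $p_{ss'}=\Tr\sigma_{ss'}$. We call the filter \emph{good} for $\tau$ if
\begin{equation}\label{eq:good}
F(\sigma_{++},\sigma_{--})>\bar p,\qquad\text{where }\ \bar p=\tfrac14\sum_{s,s'}p_{ss'} .
\end{equation}
This condition is unaffected by scaling.

The two results of this section use known techniques. The first is Maurer's advantage distillation \cite{Maurer}, analyzed by fidelity as in \cite{BA,TLR}.

\begin{lemma}\label{lem:ad}
If $\tau$ has a good filter, then it has a filter with positive probability of acceptance by both parties such that $H(S|E)>H(S|S')$ given acceptance.
\end{lemma}

\begin{proof}
Write $F=F(\sigma_{++},\sigma_{--})$. Since $F>0$, we may put
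\[
\kappa=\frac{F^4}{(p_{++}p_{--})^2},\qquad \lambda=\frac{p_{+-}p_{-+}}{p_{++}p_{--}} .
\]
By (\ref{eq:good}) and the inequality of arithmetic and geometric means, $\lambda<\kappa\le1$. Use the filter $(A_s\otimes A_{-s})^{\otimes l}$, $(B_s\otimes B_{-s})^{\otimes l}$. Then $\Pr\{S\ne S'\}=\lambda^l/(1+\lambda^l)$, so that $H(S|S')=O(l\lambda^l)$.

The event $S=S'$ has probability at least $1/2$. Given this event, $S$ is uniform and Eve's two states have squared fidelity $\kappa^l$, so her guess of $S$ is wrong with probability at least $\kappa^l/4$. The conditional entropy given this event is at least the min-entropy, hence at least $-\log_2(1-\kappa^l/4)\ge\kappa^l/4$. Telling Eve whether $S=S'$ cannot increase her uncertainty, so $H(S|E)\ge\kappa^l/8$. Take $l$ large.
\end{proof}

\begin{proposition}\label{pr:key}
Let $G$ be a finite group, possibly trivial, of product unitaries that fix $\rho$ and whose factors permute the elements of\/ $\sP$ and of\/ $\sP'$ by conjugation. Let $\cS$ be the set of $G$-invariant states with the same outcome distribution as $\rho$. If every $\tau\in\cS$ has a good filter, which may depend on $\tau$, then $(\sP,\sP')$ yields a key from $\rho$.
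\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:ad} to each $\tau\in\cS$. For a given filter, the acceptance probability and $H(S|S')$ are constant on $\cS$, and $H(S|E)$ is continuous near $\cS$. By compactness, there are filters numbered $1,\dots,J$, a number $\eta>0$ and an open set $\cU\supseteq\cS$ such that every state in $\cU$ satisfies
\begin{equation}\label{eq:margin}
H(S|E)\ge h_j+4\eta
\end{equation}
for some filter $j$. Here $h_j$ is the value of $H(S|S')$ for that filter on $\rho$. The post-processing has four steps, in which all hash functions are public and two-universal.
\begin{enumerate}
\item Permute the rounds publicly at random. Relabel the outcomes of each round by an independent public uniform element of $G$. Form $J+1$ groups of $\lfloor N/(J+1)\rfloor$ rounds.
\item Disclose the last group, and abort unless its empirical distribution is close to the outcome distribution of $\rho$. By compactness, the tolerance can be fixed so that the $G$-invariant states outside $\cU$ pass with uniformly exponentially small probability.
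\item Apply filter $j$ to the blocks of group $j$. Keep the first $M$ blocks accepted by both parties, and abort if there are fewer. Here $M$ is a sufficiently small constant fraction of $N$. Alice sends $\lceil(h_j+\eta)M\rceil$ bits for error correction and a hash value of $\lceil\eta M\rceil$ bits. Bob aborts if his corrected string has a different hash value. Both then hash their strings to $\lfloor\eta M\rfloor$ bits.
\item Add the $J$ results modulo $2$, and hash the sum to half its length.
\end{enumerate}
On $\rho^{\otimes N}$, the probability of aborting tends to zero by the law of large numbers and the Slepian-Wolf theorem. On any input, unequal keys are produced with probability at most $J2^{-\eta M}$.

For secrecy, first let the input be $\tau^{\otimes N}$. Relabeling replaces $\tau$ by its $G$-average, of which Eve holds an extension. So we may assume that $\tau$ is $G$-invariant, and by step 2 that $\tau\in\cU$. Take $j$ with (\ref{eq:margin}). Given the pattern of acceptances, the $M$ retained blocks are independent and identically distributed. The messages about them, including Bob's flag, have at most $(h_j+2\eta)M+3$ bits. By the asymptotic equipartition property and the leftover hash lemma \cite{Renner,Tomamichel}, Alice's $j$th string is exponentially close to being uniform and independent of Eve, uniformly in $\tau$. The groups are independent, so the same holds for the sum in step 4.

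For general inputs we use the postselection theorem \cite{CKR}; see also \cite{NTZLT}. Put $D=(N+1)^{(d_Ad_B)^2-1}$. For a protocol that begins with a public random permutation, the theorem bounds the distance from the ideal output, on any input, by $D$ times that on one fixed input. This input is a mixture of purified inputs $\tau^{\otimes N}$, extended by a system of dimension at most $D$ held by Eve. The extra system lowers the smooth min-entropy of the sum by at most $2\log_2D$. After the last hashing, the distance on this input is therefore exponentially small, and it remains so when multiplied by $D$.
\end{proof}

\section{Keys up to the Entanglement-Breaking Limit}\label{ss:main}

Given vectors $a_0,a_1\in\CC^{d_A}$ and $b_0,b_1\in\CC^{d_B}$, not necessarily orthogonal or normalized, write $\rho_{ij,i'j'}=\bra{a_i\otimes b_j}\rho\ket{a_{i'}\otimes b_{j'}}$.

\begin{theorem}\label{th:main}
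Let $\sP$ and $\sP'$ be informationally complete. Suppose that $\proj{a_0}$ is a positive multiple of some $P_x$, that $\proj{b_0}$ is a positive multiple of some $P'_y$, and that
\begin{equation}\label{eq:npt}
|\rho_{00,11}|^2>\rho_{01,01}\,\rho_{10,10}
\end{equation}
for some $a_1,b_1$. Then $(\sP,\sP')$ yields a key from $\rho$.
\end{theorem}

\begin{corollary}\label{co:main}\mbox{}
\begin{enumerate}
\item[(i)] The six-state measurements yield a key from a Bell-diagonal state if and only if it is entangled. In particular, they yield a key from $\rho_Q$ if and only if $Q<1/3$.
\item[(ii)] Every entangled two-qubit state yields a key under the six-state measurements, provided Bob's three bases are rotated by a suitable fixed unitary. Hence a channel from a qubit to a qubit supports prepare-and-measure key distribution if and only if it is not entanglement breaking.
\item[(iii)] Every one-copy distillable state yields a key under suitable single-copy measurements.
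\item[(iv)] For a prime power $q$, the scheme with $q+1$ mutually unbiased bases yields a key on the $q$-dimensional depolarizing channel with error rate $Q\le1-1/q$ if and only if $Q<(q-1)/(q+1)$.
\end{enumerate}
\end{corollary}

\emph{Remarks.} A state is one-copy distillable if its partial transpose $\rho^\Gamma$ has a negative expectation on some vector of Schmidt rank two. In (iv), advantage distillation on the sifted key reaches $2(q-1)/(2q+1+\sqrt5)$ \cite{BA}.

\begin{proof}[Proof of Theorem~\ref{th:main}]
By informational completeness, $\rho$ is the only state with its outcome distribution. So by Proposition~\ref{pr:key}, it suffices to find a good filter for $\rho$.

Multiply $a_1$ by a phase so that $c=\rho_{00,11}>0$. Multiplying $a_1$ and dividing $b_1$ by the same positive number preserves $c$ and the product $\rho_{01,01}\rho_{10,10}$. By (\ref{eq:npt}), we can therefore arrange that
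\[
\beta=\max\{\rho_{01,01},\rho_{10,10}\}<c .
\]
Fix $k$ with $c^k>3\beta^k$. Let $\rho_A,\rho_B$ be the marginals of $\rho$, put
\[
\mu_i=\bra{a_i}\rho_A\ket{a_i}^k+\bra{b_i}\rho_B\ket{b_i}^k,\qquad i=0,1,
\]
and fix $\vep>0$ with $\vep\mu_1<c^k-3\beta^k$. For $t>0$ and $s=\pm$, define
\begin{equation}\label{eq:filter}
\begin{aligned}
u_s&=a_0^{\otimes k}+st\,a_1^{\otimes k},&\qquad A_s&=\proj{u_s}+\vep I,\\
v_s&=b_0^{\otimes k}+st\,b_1^{\otimes k},& B_s&=\proj{v_s}+\vep I .
\end{aligned}
\end{equation}

These operators form a filter when $t$ is small. Indeed, the products $P_{x_1}\otimes\cdots\otimes P_{x_k}$ span the Hermitian matrices. Hence $\proj{u_s}-\proj{a_0}^{\otimes k}$ is a combination of them with real coefficients of size $O(t)$. The operator $\vep I$ is the combination with every coefficient equal to $\vep$, and $\proj{a_0}^{\otimes k}$ is a positive multiple of one product. For small $t$, the sum of the three has nonnegative coefficients. The same applies to $B_s$. Fix such a $t$.

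To verify (\ref{eq:good}), form the block matrices $K_s=[\,u_s\ \ \sqrt\vep I\,]$ and $L_s=[\,v_s\ \ \sqrt\vep I\,]$, and put
\[
V_{ss'}=\sqrt{\rho^{\otimes k}}\,(K_s\otimes L_{s'}).
\]
Then $\sigma_{ss'}=V_{ss'}V_{ss'}^\dagger$. By (\ref{eq:uhlmann}), $F(\sigma_{++},\sigma_{--})$ is at least
\[
\Lambda=\re\Tr V_{++}^\dagger V_{--}
=\re\Tr\rho^{\otimes k}\big[(\ket{u_-}\bra{u_+}+\vep I)\otimes(\ket{v_-}\bra{v_+}+\vep I)\big].
\]
Let $e_{ij}=\sqrt{\rho^{\otimes k}}\,(a_i^{\otimes k}\otimes b_j^{\otimes k})$, so that $\langle e_{ij},e_{i'j'}\rangle=(\rho_{ij,i'j'})^k$ and
\[
\sqrt{\rho^{\otimes k}}\,(u_\pm\otimes v_\pm)=(e_{00}+t^2e_{11})\pm t(e_{01}+e_{10}).
\]
Expanding, we obtain
\[
\Lambda=\|e_{00}+t^2e_{11}\|^2-t^2\|e_{01}+e_{10}\|^2+\vep(\mu_0-t^2\mu_1)+\vep^2 .
\]
The average of $A_+$ and $A_-$ is $\proj{a_0}^{\otimes k}+t^2\proj{a_1}^{\otimes k}+\vep I$, and similarly for Bob. Hence
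\[
\bar p=\|e_{00}\|^2+t^2\big(\|e_{01}\|^2+\|e_{10}\|^2\big)+t^4\|e_{11}\|^2+\vep(\mu_0+t^2\mu_1)+\vep^2 .
\]
In the difference, only the terms of order $t^2$ remain:
\begin{equation}\label{eq:identity}
\Lambda-\bar p=t^2\big(2c^k-\|e_{01}+e_{10}\|^2-\|e_{01}\|^2-\|e_{10}\|^2-2\vep\mu_1\big).
\end{equation}
Since $\|e_{01}\|^2,\|e_{10}\|^2\le\beta^k$, this is at least $2t^2(c^k-3\beta^k-\vep\mu_1)>0$. The filter is good.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{co:main}]
The `only if' parts hold because separable states give no key.

(i) A Bell-diagonal state is entangled exactly when one of its eigenvalues exceeds $1/2$. Suppose this is one of the eigenvalues $\lambda_\pm$ belonging to $\ket{00}\pm\ket{11}$. With $a_i=b_i=\ket i$, we have
\[
2|\rho_{00,11}|=|\lambda_+-\lambda_-|>1-\lambda_+-\lambda_-=2\rho_{01,01}=2\rho_{10,10}.
\]
In the other case, exchange $b_0$ and $b_1$. The largest eigenvalue of $\rho_Q$ is $1-3Q/2$.

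(iii) Write the vector of Schmidt rank two as $\chi=a_0\otimes\bar b_1+a_1\otimes\bar b_0$, where the bar denotes complex conjugation. Then
\[
0>\bra\chi\rho^\Gamma\ket\chi=\rho_{01,01}+\rho_{10,10}+2\re\rho_{00,11},
\]
which implies (\ref{eq:npt}). Take any informationally complete measurements that contain multiples of $\proj{a_0}$ and $\proj{b_0}$.

(ii) For an entangled two-qubit state, $\rho^\Gamma$ has a negative eigenvalue \cite{HHH}. Its eigenvector can be written as in (iii) with $a_i=\ket i$. Rotate Bob's bases so that one of them contains $b_0/\|b_0\|$. Finally, a channel is entanglement breaking exactly when its Choi state is separable.

(iv) The measurement is informationally complete \cite{WF}, and we take one of its bases as the standard one. The Choi state is $\eta\Phi+(1-\eta)I/q^2$ with $Q=(1-\eta)(q-1)/q$. It is separable for $0\le\eta\le1/(q+1)$ \cite{HH}. With $a_i=b_i=\ket i$, condition (\ref{eq:npt}) reads $\eta/q>(1-\eta)/q^2$, that is, $\eta>1/(q+1)$.
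\end{proof}

For the six-state scheme, the filter can be written out. Label the outcome $(\ket0+\omega\ket1)/\sqrt2$ by $\omega(x)=\omega\in\{\pm1,\pm i\}$, and put $\omega(x)=0$ for the outcomes $\ket0$ and $\ket1$. Then $\ket0\bra1=\frac32\sum_x\omega(x)P_x$. With $\vep=2t(3/2)^k$, the operators (\ref{eq:filter}) have coefficients proportional to
\[
f_s(x)=\mathbf 1\{x=0\cdots0\}+t^2\,\mathbf 1\{x=1\cdots1\}+2^{1-k}t\Big(1+s\re\prod_{i=1}^k\omega(x_i)\Big).
\]
Thus most accepted blocks are all-zero blocks in the $Z$ basis, and they receive a random sign. They conceal a few blocks in the $X$ and $Y$ bases, whose sign is a parity. For $\rho_Q$, the identity (\ref{eq:identity}) becomes
\[
\Lambda-\bar p=2^{1-k}t^2\big[(1-2Q)^k-2Q^k-2\vep\big].
\]
So length $k$, with $t$ small, suffices for $Q<1/(2+2^{1/k})$. Already $k=2$ exceeds $29.2\%$.

\section{Mixtures of Gaussian Vectors}\label{ss:gauss}

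For $k\ge2$, the operator $\ket0\bra1^{\otimes k}+\ket1\bra0^{\otimes k}$ is not in the span of the BB84 products, so the filter above is unavailable. We will use instead mixtures of many product states close to $\ket{0\cdots0}$. In a limit, Eve then holds Gaussian vectors, and this section treats the limit. The aim is to find a mixture in which she can hardly detect one added component.

Let $(\psi_t)_{t\in\RR^d}$ be a continuous family of unit vectors in a Hilbert space. For a weight $g\ge0$, which need not be integrable, put
\[
\sigma_g[\xi]=\int g(t)\,|\langle\xi,\psi_t\rangle|^2dt,\qquad
R(g,t)=\frac2\pi\int_0^\infty\sup_{\|\xi\|=1}\frac{|\langle\xi,\psi_t\rangle|^2}{\sigma_g[\xi]+\lambda^2}\,d\lambda .
\]
Both take values in $[0,\infty]$. If $g$ is integrable, then $\sigma_g[\cdot]$ is the quadratic form of the trace-class operator $\sigma_g=\int g(t)\proj{\psi_t}\,dt$, and
\begin{equation}\label{eq:R}
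R(g,t)=\langle\psi_t,\sigma_g^{-1/2}\psi_t\rangle
\end{equation}
in the sense of the spectral theorem. In general, $R$ depends on the family only through its inner products, is nonincreasing in $g$, and satisfies $R(Cg,t)=C^{-1/2}R(g,t)$.

\begin{lemma}\label{lem:R}\mbox{}
\begin{enumerate}
\item[(i)] If $g_j\uparrow g$ and $R(g_1,t)<\infty$, then $R(g_j,t)\downarrow R(g,t)$.
\item[(ii)] If $g$ is integrable and $\Delta=\int\proj{\psi_t}\,d\nu(t)$ for a finite measure $\nu$, then
\[
\Tr(2\sigma_g+\Delta)-2F(\sigma_g+\Delta,\sigma_g)\le\Big(\frac12\int R(g,t)\,d\nu(t)\Big)^2 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Fix $\lambda>0$. The reciprocal of the supremum in $R(g_j,t)$ is the infimum of $\sigma_{g_j}[\xi]+\lambda^2\|\xi\|^2$ subject to $\langle\xi,\psi_t\rangle=1$. These infima increase with $j$, and are at most the infimum for $g$. If they are bounded, a subsequence of near-minimizers converges weakly, and Fatou's lemma shows that the infimum for $g$ is at most their limit. So in every case the suprema converge to that for $g$. Now use dominated convergence in $\lambda$.

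(ii) Put $D=\sqrt{\sigma_g+\Delta}-\sqrt{\sigma_g}\ge0$. Since $F(\sigma,\sigma')\ge\Tr\sqrt\sigma\sqrt{\sigma'}$, the left side is at most $\Tr D^2\le(\Tr D)^2$. With $C_\lambda=\sigma_g+\lambda^2I$,
\[
D=\frac2\pi\int_0^\infty\lambda^2\big[C_\lambda^{-1}-(C_\lambda+\Delta)^{-1}\big]d\lambda
\le\frac2\pi\int_0^\infty\lambda^2\,C_\lambda^{-1}\Delta\,C_\lambda^{-1}\,d\lambda .
\]
By (\ref{eq:R}), the trace of the right side is $\frac12\int R(g,t)\,d\nu(t)$.
\end{proof}

From now on, $\psi_t(z)=(2\pi)^{-1/4}e^{-(z-t)^2/4}$ in $L^2(\RR)$. For real $t,t'$ we have $\langle\psi_t,\psi_{t'}\rangle=e^{-(t-t')^2/8}$. The family is analytic in $t\in\CC$, with $\|\psi_t\|=e^{(\im t)^2/4}$.

\begin{lemma}\label{lem:hardy}
Let $g_\mu(t)=e^{-\mu t^2/2}$. For $\mu>-1$ and $\vep>0$, there is a constant $C$ such that
\[
R(g_\mu,t)\le C\,(1+|t|^{-3/4})\exp\Big[\Big(\frac{\sqrt{1+\mu}-1}2+\vep\Big)t^2\Big],\qquad t\ne0 .
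\]
For $\mu>0$, this holds for all real $t$ without the factor $1+|t|^{-3/4}$. For $\mu=-1$, we have $R(g_\mu,t)=0$.
\end{lemma}

\begin{proof}
Write $g=g_\mu$.

\emph{Case $\mu>0$.} The kernel
\[
\cK(t,t')=\Big(\frac{1+\mu}{2\pi}\Big)^{1/4}\exp\Big[-\frac{t^2+t'^2}4+\frac{\sqrt{1+\mu}}2\,tt'\Big]
\]
is positive semidefinite, and Gaussian integration gives
\[
\int\cK(t,z)g(z)\cK(z,t')\,dz=e^{-(t-t')^2/8}.
\]
So we may replace $\psi_t$ by $\phi_t=\sqrt g\,\cK(\cdot,t)$. Then $\sqrt{\sigma_g}$ is the positive Hilbert-Schmidt operator with kernel $\sqrt{g(z)}\,\cK(z,z')\sqrt{g(z')}$. The Cauchy-Schwarz inequality for $\cK$ gives $|\langle\xi,\phi_t\rangle|^2\le\cK(t,t)\langle\xi,\sqrt{\sigma_g}\,\xi\rangle$ for all $\xi$. Hence $R(g,t)\le\cK(t,t)$, as required.

\emph{Case $\mu=0$.} This follows from the first case, because $g_0\ge g_{\mu'}$ for every $\mu'>0$.

\emph{Case $-1<\mu<0$.} Write $\mu=-\sin^2\vartheta$ with $0<\vartheta<\pi/2$. Let $\xi$ be a unit vector with $M=\sigma_g[\xi]<\infty$. The entire function $\varphi(z)=\langle\xi,\psi_z\rangle$ satisfies $|\varphi(z)|\le e^{(\im z)^2/4}$. Given $t\ne0$ and $\theta\in[1/4,3/4]$, put $y_0=(1-\theta)\vartheta$ and $T=t/\cos y_0$. On the strip $0\le y\le\vartheta$, consider
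\[
U(x+iy)=\ln\big|\varphi(T\cosh(x+iy))\big|^2+\frac{T^2\sin^2\vartheta}4\Big[1+\frac{\cosh2x\,\sin(\vartheta-2y)}{\sin\vartheta}\Big].
\]
The second term is harmonic, so $U$ is subharmonic. On the upper edge, $U\le0$, since $T\cosh(x+i\vartheta)$ has imaginary part $T\sinh x\sin\vartheta$. On the lower edge, $e^{U(x)}$ is the value of $g|\varphi|^2$ at $T\cosh x$, whence
\[
\int_\RR e^{U(x)}\,|T\sinh x|\,dx\le2M .
\]
In the strip, $U\le O(e^{2|x|})$, and $2<\pi/\vartheta$. The Phragm\'en-Lindel\"of principle therefore gives
\[
U(iy_0)\le\theta\int_\RR U(x)\,k_\theta(x)\,dx,
\]
where $\theta k_\theta(x)dx$ is the harmonic measure of the lower edge seen from $iy_0$. Here $k_\theta$ is a bounded probability density that decays like $e^{-\pi|x|/\vartheta}$. Write $U=\ln(e^U|T\sinh x|)-\ln|T\sinh x|$, and apply Jensen's inequality to the first term. Since $\ln|\sinh x|$ is integrable against $k_\theta$, we get $e^{U(iy_0)}\le C_\theta(M/|T|)^\theta$, with $C_\theta$ independent of $t$ and $\xi$. As $T\cosh(iy_0)=t$ and $|T|\ge|t|$, this means
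\[
|\varphi(t)|^2\le C_\theta\,M^\theta\,(1+|t|^{-3/4})\,e^{-E(\theta)t^2},\qquad
E(\theta)=\frac{\sin^2\vartheta}{4\cos^2y_0}\Big[1+\frac{\sin(\vartheta-2y_0)}{\sin\vartheta}\Big].
\]
The function $E$ is continuous, and $E(1/2)=\sin^2(\vartheta/2)=(1-\sqrt{1+\mu})/2$. Insert the bound into the definition of $R$, and use $M^\theta/(M+\lambda^2)\le\lambda^{2\theta-2}$. Take $\theta$ slightly above $1/2$ for $\lambda\le1$, and slightly below $1/2$ for $\lambda>1$. Both integrals then converge, and the assertion follows.

\emph{Case $\mu=-1$.} We use the $L^2$ form of Hardy's uncertainty principle, due to Cowling and Price \cite{CP}. Let $\hat\varphi(k)=\int\varphi(t)e^{-ikt}dt$. If $e^{at^2}\varphi$ and $e^{bk^2}\hat\varphi$ are square integrable, with $a,b>0$ and $ab\ge1/4$, then $\varphi=0$. Our $\varphi$ is the convolution $\bar\xi*\psi_0$, so $e^{k^2}\hat\varphi$ is square integrable and nonzero. Hence $e^{t^2/4}\varphi$ is not square integrable. Thus $\sigma_g[\xi]=\infty$ for every unit vector $\xi$, and $R=0$.
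\end{proof}

The weight $g_{-1}$ hides an added component completely, but it is not integrable. The next proof carries this property over to integrable weights in finitely many steps.

\begin{proposition}\label{pr:gauss}
Let $m_1,m_2\ge0$ with $m_1+m_2<\sqrt3/2$, and put
\[
\Psi_{\alpha\gamma}=\psi_{\sqrt{m_1}(\alpha+\gamma)}\otimes\psi_{\sqrt{m_2}(\alpha-\gamma)},\qquad \alpha,\gamma\in\RR .
\]
There are finitely supported measures $\nu_+,\nu_-\ge0$ on $\RR$ such that (\ref{eq:good}) holds for the operators
\begin{equation}\label{eq:limit}
\sigma_{ss'}=\iint e^{\alpha\gamma}\,\proj{\Psi_{\alpha\gamma}}\;d\nu_s(\alpha)\,d\nu_{s'}(\gamma).
\end{equation}
\end{proposition}

\begin{proof}
Increasing $m_1$ or $m_2$ amounts, up to an isometry, to tensoring each $\Psi_{\alpha\gamma}$ with another unit vector. This preserves $\bar p$ and cannot increase the fidelity. So assume $m_1,m_2>0$.

For a positive continuous function $w$ on $\RR$, let $R_w(\gamma)$ be the value of $R$ for the family $\Psi$ and the weight $w(\alpha)w(\gamma)e^{\alpha\gamma}$, taken at the point $(0,\gamma)$. By symmetry, the value at $(\gamma,0)$ is the same. Put
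\[
L(w)=\int w(\gamma)R_w(\gamma)\,d\gamma .
\]
We first show that $L(w)$ can be made small with an integrable weight.

\emph{Gaussian weights.} For $-m_1\le r\le1$, let $w_r(\alpha)=e^{-(r+1/2)\alpha^2}$. Then
\[
w_r(\alpha)w_r(\gamma)e^{\alpha\gamma}=e^{-r(\alpha+\gamma)^2/2}\,e^{-(r+1)(\alpha-\gamma)^2/2}.
\]
Up to a constant factor from the change of variables, it follows that
\[
R_{w_r}(\gamma)=R\big(g_{r/m_1},\sqrt{m_1}\,\gamma\big)\;R\big(g_{(r+1)/m_2},-\sqrt{m_2}\,\gamma\big).
\]
For $r>0$, this is immediate from (\ref{eq:R}). For $r\le0$, replace $g_{r/m_1}(t)$ by $\min\{g_{r/m_1}(t),je^{-t^2}\}$ and let $j\to\infty$, using Lemma~\ref{lem:R}(i). Note that $r+1>0$. Lemma~\ref{lem:hardy} now gives $L(w_{-m_1})=0$ and, for $r>-m_1$ and any $\vep>0$,
\begin{equation}\label{eq:dom}
w_r(\gamma)R_{w_r}(\gamma)\le C\,(1+|\gamma|^{-3/4})\,e^{-(\Gamma(r)/2-\vep)\gamma^2},
\end{equation}
where $C$ does not depend on $\gamma$, and
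\[
\Gamma(r)=2r+1+m_1+m_2-\sqrt{m_1(m_1+r)}-\sqrt{m_2(m_2+r+1)} .
\]

\emph{Positivity of $\Gamma$.} Put $z_0=\sqrt{m_1}+i\sqrt{m_2}$ and $z_1=\sqrt{m_1+r}+i\sqrt{m_2+r+1}$. Then $\Gamma(r)=|z_1|^2-\re(z_1\bar z_0)$ and $\re(z_0^2-z_1^2)=1$. If $\Gamma(r)\le0$, then $\zeta=z_1/z_0$ satisfies $|\zeta|^2\le\re\zeta$, and so
\[
|1-\zeta^2|^2=1+2|\zeta|^2+|\zeta|^4-4(\re\zeta)^2\le1+2|\zeta|^2-3|\zeta|^4\le\tfrac43 .
\]
This gives $1\le|z_0|^2|1-\zeta^2|\le2(m_1+m_2)/\sqrt3$, contrary to the hypothesis. Hence $\Gamma\ge\Gamma_0$ on $[-m_1,1]$ for some $\Gamma_0>0$.

\emph{Passage to integrable weights.} Let $\ell(r)$ be the infimum of $L(w)$ over continuous $w$ such that $w/w_r$ lies between two positive constants. We claim that
\[
\ell(r')\le\ell(r)\qquad\text{whenever }-m_1\le r<r'\le\min\{1,\,r+\Gamma_0/4\}.
\]
Let $w$ be admissible for $r$, and put $w^{(j)}=\min\{w,jw_{r'}\}$ for $j\ge1$. These functions are admissible for $r'$ and increase to $w$. They lie above a fixed positive multiple of $w_{r'}$ and below a fixed multiple of $w_r$. Hence $w^{(j)}R_{w^{(j)}}$ is at most a constant times
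\[
w_r(\gamma)R_{w_{r'}}(\gamma)=e^{(r'-r)\gamma^2}\,w_{r'}(\gamma)R_{w_{r'}}(\gamma),
\]
which is integrable by (\ref{eq:dom}). Lemma~\ref{lem:R}(i) and dominated convergence give $L(w^{(j)})\to L(w)$, proving the claim. Since $\ell(-m_1)=0$, finitely many steps give $\ell(1)=0$.

\emph{The two measures.} Choose $w$ admissible for $r=1$ with $L(w)<1/2$. Its weight on $\RR^2$ is integrable, and $R_w(0)<\infty$ by Lemma~\ref{lem:hardy}. Let $\nu_-$ have density $w$, and let $\nu_+$ be $\nu_-$ plus an atom of mass $\delta$ at $0$. In (\ref{eq:limit}), we then have
\[
p_{++}+p_{--}-p_{+-}-p_{-+}=\delta^2,
\]
and
\[
\sigma_{++}-\sigma_{--}=\delta\int w(\gamma)\big(\proj{\Psi_{0\gamma}}+\proj{\Psi_{\gamma0}}\big)d\gamma+\delta^2\proj{\Psi_{00}} .
\]
The first identity says that $(p_{++}+p_{--})/2=\bar p+\delta^2/4$. By Lemma~\ref{lem:R}(ii),
\[
F(\sigma_{++},\sigma_{--})-\bar p\ \ge\ \frac{\delta^2}4-\frac12\Big(\delta L(w)+\frac{\delta^2}2R_w(0)\Big)^2,
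\]
which is positive for small $\delta>0$. Fix such a $\delta$. Finally, restrict $w$ to a long interval and replace the integrals by Riemann sums. The four operators converge in the trace norm, so the strict inequality persists for finitely supported measures.
\end{proof}

\section{BB84 beyond Twenty Percent}\label{ss:bb84}

\begin{theorem}\label{th:bb84}
The BB84 measurements yield a key from $\rho_Q$ for every $Q<\sqrt3-3/2$.
\end{theorem}

\emph{Remark.} The limit taken below is an elementary form of local asymptotic normality for qubits \cite{GK}.

\begin{proof}
Apply Proposition~\ref{pr:key} with the group generated by $X\otimes X$ and $Z\otimes Z$. Every $\tau\in\cS$ has the form
\[
\tau=\tfrac14\big[I+(1-2Q)(X\otimes X+Z\otimes Z)+y\,Y\otimes Y\big]
\]
with $y$ real. Fix such a $\tau$. Let $\beta$, $c$ and $c'$ be its entries $\tau_{01,01}=\tau_{10,10}$, $\tau_{00,11}$ and $\tau_{01,10}$ in the standard basis, each divided by $\tau_{00,00}$. Then
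\[
\beta=\frac Q{1-Q},\qquad c+c'=\frac{1-2Q}{1-Q},\qquad|c'|\le\beta .
\]
Put $m_1=(\beta+c')/(c+c')$ and $m_2=(\beta-c')/(c+c')$. These are nonnegative, and their sum $m=2Q/(1-2Q)$ is less than $\sqrt3/2$ by the assumption on $Q$. Take $\nu_\pm$ from Proposition~\ref{pr:gauss}. Below, $\alpha,\gamma,\alpha',\gamma'$ range over the finite union of their supports.

Let $\vep_n=n^{-1/4}$, and define
\[
u_\alpha=\ket0+\frac{\alpha}{\sqrt{2(c+c')n}}\ket1,\qquad K_\alpha=[\,u_\alpha\ \ \sqrt{\vep_n}I\,].
\]
A real symmetric $2\times2$ matrix is a nonnegative combination of the BB84 projections if both diagonal entries are at least the modulus of the off-diagonal entry. For large $n$, this holds for $K_\alpha K_\alpha^\dagger=\proj{u_\alpha}+\vep_nI$. Hence
\[
A_s=B_s=\sum_\alpha\nu_s(\{\alpha\})\,e^{-m\alpha^2/4}\,(K_\alpha K_\alpha^\dagger)^{\otimes n}
\]
is a filter. Put $Z_n=\tau_{00,00}+\vep_n+\vep_n^2$ and
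\[
V_{\alpha\gamma}=Z_n^{-n/2}\,e^{-m(\alpha^2+\gamma^2)/8}\,\big[\sqrt\tau\,(K_\alpha\otimes K_\gamma)\big]^{\otimes n}.
\]
Up to the common factor $Z_n^n$, Eve's operators for this filter are
\[
\sum_{\alpha,\gamma}\nu_s(\{\alpha\})\,\nu_{s'}(\{\gamma\})\,V_{\alpha\gamma}V_{\alpha\gamma}^\dagger .
\]
Regard each matrix $V_{\alpha\gamma}$ as a vector, with the Hilbert-Schmidt inner product. Then $V_{\alpha\gamma}V_{\alpha\gamma}^\dagger$ is a partial trace of $\proj{V_{\alpha\gamma}}$, so it suffices to verify (\ref{eq:good}) with the latter in place of the former. After this replacement, (\ref{eq:uhlmann}) shows that both sides of (\ref{eq:good}) are continuous functions of the Gram matrix of the $V_{\alpha\gamma}$, whose size does not depend on $n$.

Both marginals of $\tau$ equal $I/2$. So one tensor factor contributes
\begin{align*}
&\Tr\tau\big(K_{\alpha'}K_\alpha^\dagger\otimes K_{\gamma'}K_\gamma^\dagger\big)\\
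&\quad=\bra{u_\alpha\otimes u_\gamma}\tau\ket{u_{\alpha'}\otimes u_{\gamma'}}
+\frac{\vep_n}2\big(\langle u_\alpha,u_{\alpha'}\rangle+\langle u_\gamma,u_{\gamma'}\rangle\big)+\vep_n^2\\
&\quad=Z_n\Big[1+\frac{c(\alpha\gamma+\alpha'\gamma')+\beta(\alpha\alpha'+\gamma\gamma')+c'(\alpha\gamma'+\gamma\alpha')}{2(c+c')\,n}+o(1/n)\Big].
\end{align*}
Taking the $n$th power and completing the squares, we find that $\langle V_{\alpha\gamma},V_{\alpha'\gamma'}\rangle$ converges to
\[
\exp\Big[\frac{\alpha\gamma+\alpha'\gamma'}2-\frac{m_1}8(\alpha+\gamma-\alpha'-\gamma')^2-\frac{m_2}8(\alpha-\gamma-\alpha'+\gamma')^2\Big].
\]
This is the Gram matrix of the vectors $e^{\alpha\gamma/2}\Psi_{\alpha\gamma}$. By Proposition~\ref{pr:gauss}, the filter is good for $\tau$ when $n$ is large.
\end{proof}

\section{Summary and Remarks}\label{ss:sum}

We have shown that single-copy measurements and classical post-processing give a secret key from every entangled two-qubit state. The six-state scheme tolerates exactly the error rates below $1/3$, and BB84 tolerates at least those below $\sqrt3-3/2$. In view of \cite{SBE,Resolution,Tight}, announcing the bases strictly lowers the threshold of both schemes. We close with four remarks.

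(I) The filter (\ref{eq:filter}) leads back to the range of the conjugate codes of \cite{Hamada}. The normalized Gram matrix of the four matrices $V_{ss'}$ is a two-qubit state. Measuring it in the standard basis gives $S$ and $S'$, and its purifying system contains Eve's. Let $e$ be its error rate, and put $b=\Lambda/(2\bar p)$. Then $1/2<b\le1-e$ by (\ref{eq:identity}) and positivity. After a Pauli twirl and a repetition check of even length $l$, the bit and phase error rates satisfy
\[
e_1=\frac{e^l}{e^l+(1-e)^l},\qquad 1-2e_2\ge\frac{b^l}{e^l+(1-e)^l}.
\]
Since $b^2>e(1-e)$, which is Chau's condition \cite{Chau}, the rate $1-h(e_1)-h(e_2)$ is positive for large $l$.

(II) Several ingredients have precedents. Noise is added to the sifted key in \cite{KGR}, and is analyzed through its purification in \cite{RS}. The SARG04 protocol \cite{SARG} replaces the announcement of bases by a different announcement. Outcomes in mismatched bases are used for channel estimation in \cite{WMU}. What is added here is the use of secret bases and noise to reproduce the effect of an entangled measurement.

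(III) Our results concern thresholds. The key rates are positive but extremely small, and we have not tried to optimize them. The model assumes ideal devices, which in particular do not leak the choice of bases.

(IV) We have not determined the threshold of BB84 without sifting. It lies between $\sqrt3-3/2$ and $1/4$, and we see no reason for the lower value to be optimal. We also do not know whether Corollary~\ref{co:main}(iii) extends to all distillable states.

\end{document}
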